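\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\gm}{\mathfrak{g}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\UC}{\mathrm{UC}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

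\begin{document}
\title{Space-time fluctuations of the inhomogeneous exponential jump model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the joint limit law of the height function at several space-time points in the inhomogeneous exponential jump model of Borodin and Petrov, for every $q\in(0,1)$, with a general speed function and roadblocks. Along a characteristic the limit is the narrow wedge KPZ fixed point, run with an explicit clock. Critical roadblocks insert Brownian reflections into it, and in the Gaussian phase the limit is Brownian last passage percolation. Distinct characteristics are asymptotically independent. In particular, the two sides of a traffic jam fluctuate independently, as was predicted from simulations.

The proofs rest on an exact duality for the model viewed as a tandem of queues. It takes the place of an order preserving coupling.
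\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
The inhomogeneous exponential jump model of Borodin and Petrov \cite{BP} is a particle system on the half line which stays solvable when its jump rates depend on the position in an arbitrary way. The main result of that paper \cite[Theorem 2.12]{BP} is the limit law of the height function at \emph{one} space-time point. Depending on the phase, it is the GUE Tracy--Widom law, a Baik--Ben Arous--P\'ech\'e (BBP) law, or the law of the top eigenvalue of a finite GUE matrix. A slow stretch or a slow roadblock can make the limit shape discontinuous, which is called a traffic jam. On the basis of simulations, \cite[Sections 1.3 and 2.5]{BP} predicted that the two sides of a jam fluctuate independently.

The only multipoint limits for this model that we know of concern the determinantal case $q=0$. There Knizel, Petrov and Saenz \cite{KPS} obtained the Airy$_2$ process at one location and several times, as well as a crossover law near a jam. Their Schur process does not give joint laws at several locations.

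More is known for homogeneous models. Dimitrov \cite{Dim} proved two-point convergence for the stochastic six vertex model with small $q$. Aggarwal, Corwin and Hegde \cite{ACH1,ACH2} proved that ASEP and the stochastic six vertex model converge to the KPZ fixed point \cite{MQR} and the directed landscape \cite{DOV}. Vir\'ag \cite{Vir} obtained the KPZ fixed point for polymer models, and Dauvergne and Zhang \cite{DZ} showed how to pass from the fixed point to the landscape in monotone couplings. These full scaling limits use a colored model, a polymer structure, or a monotone coupling. None of these is at hand here: an extra particle can stop a flying one, so the basic coupling does not preserve order.

\subsection{Asymptotic behavior}
We extend all three parts of the theorem of \cite{BP} to joint laws at arbitrary times and locations, under the same hypotheses on the parameters. The region under the edge of the limit shape is organized by characteristics, labeled by the current $\omega$ that they carry. Theorem \ref{thm:main} says the following.
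\begin{enumerate}
\item[\bf1.] Along a characteristic in the Tracy--Widom phase, the height function converges to the narrow wedge KPZ fixed point. The location $x$ acts as time, and the inhomogeneity enters only through a clock $\gamma_\omega(x)$. In particular, the profile at a fixed time converges to the Airy$_2$ process.
\item[\bf2.] Along the BBP transition curves, each critical roadblock applies one Brownian reflection to this process.
\item[\bf3.] In the Gaussian phase, the limit is Brownian last passage percolation, with one line for each critical roadblock.
\item[\bf4.] Fields attached to different currents are asymptotically independent. This proves the prediction of \cite{BP} for both kinds of traffic jams.
\end{enumerate}
On the way we prove convergence to the KPZ fixed point for general inflow of particles (Theorem \ref{thm:inflow}).

\subsection{Methods}
We regard the flux through a location as a path indexed by time, and let it evolve in $x$. This evolution is dual to its time reversal (Theorem \ref{thm:duality}). The duality function is the Hall--Littlewood Gibbs weight of \cite{CD,ACH1}. The identity is suggested by the commutation of transfer matrices as in \cite{BBW}, and is a $q$-analogue of the skew time reversibility of TASEP \cite{MQR}; see also the dualities of \cite{FKZ}. We have not found it in this form, and we prove it directly. It yields monotonicity in law without any coupling.

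To identify the limit along one characteristic we use the idea of Vir\'ag \cite{Vir} that one-point BBP statistics determine the KPZ fixed point. The two lemmas of Appendix \ref{sec:app} are his, in a form adapted to our setting. For independence we compare martingales built from independent dual processes. In last passage percolation such independence is usually derived by localizing geodesics (e.g., \cite{FN}), which our model does not have.

\subsection{Remark. What is not covered}
Convergence is in finite-dimensional distributions; we do not prove tightness in the uniform topology. We do not describe the microscopic structure of a jam. For very irregular speed functions there is also a region outside the three phases, see Remark \ref{rmk:phases}.

\subsection{Outline}
Section \ref{sec:model} states the results. Section \ref{sec:queues} proves the duality, and Section \ref{sec:onepoint} derives one-point asymptotics with general BBP parameters. Section \ref{sec:one} treats a single characteristic, and Section \ref{sec:indep} proves independence. Appendix \ref{sec:app} collects what we need about Brownian last passage percolation.

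\section{Model and main results}\label{sec:model}

\subsection{Definition of the model}
Fix $q\in(0,1)$ and a piecewise continuous speed function $\xi$ on $[0,\infty)$ which has one-sided limits, is bounded away from $0$, and has $\xi^*:=\sup\xi<\infty$. Fix a locally finite set of roadblocks $b>0$ with parameters $p(b)\in(0,1)$. We call the origin and the roadblocks \emph{sites}, and put $p(0)=0$. The parameter $\lambda$ tends to infinity.

Initially there is an infinite stack of particles at $0$ and nothing else. A stack of $\eta$ particles at $y$ releases one of them at rate $\xi(y)(1-q^\eta)$. The released particle flies to the right in zero time, and stops spontaneously at rate $\lambda$ per unit length. It passes each particle on its way with probability $q$ and each roadblock $b$ with probability $p(b)$, and stays at the place of its first failure. Let $h(t,x)$ be the number of particles in $[x,\infty)$ at time $t$.

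If the stacks to the left of $x$ have sizes $\eta_1,\eta_2,\dots$ from right to left, the $k$th sends particles to $[x,\infty)$ at rate at most $\xi^*(1-q^{\eta_k})q^{\eta_1+\dots+\eta_{k-1}}$. Summing over $k$,
\begin{equation}\label{rate}
h(\cdot,x)\text{ is a counting process of intensity at most }\xi^*.
\end{equation}

\subsection{Characteristics}
As in \cite{BP}, set
\[
\phi_n(w)=(w\partial_w)^n\sum_{j\ge0}\frac{q^jw}{1-q^jw},\qquad \Phi_n(w\mid x)=\int_0^x\phi_n\Big(\frac w{\xi(y)}\Big)dy .
\]
Let $\W^\circ_x$ be the essential infimum of $\xi$ on $(0,x)$, and let $\W_x$ be the minimum of $\W_x^\circ$ and the speeds at the sites in $[0,x)$.

\begin{definition}
A \emph{label} $\omega>0$ is \emph{admissible} at $x$ if $\omega\le\W_x$ and $\omega<\W_x^\circ$. A site $b$ is \emph{critical} for $\omega$ if $\xi(b)=\omega$. Put
\[
\ell_\omega(\tau,x)=\omega\tau-\Phi_1(\omega\mid x),\qquad
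\tau_\omega(x)=\frac{\Phi_2(\omega\mid x)}\omega,\qquad
\gamma_\omega(x)=\frac{\Phi_3(\omega\mid x)-\Phi_2(\omega\mid x)}2 .
\]
\end{definition}
Note that $\partial_\omega\Phi_1=\tau_\omega$ and $\omega^2\partial^2_\omega\Phi_1=2\gamma_\omega>0$. The curve $\tau=\tau_\omega(x)$ is the characteristic with label $\omega$. The phases of \cite{BP} consist of the following points $(\tau,x)$, with $\omega$ admissible at $x$:
\begin{center}
\begin{tabular}{l|l}
Tracy--Widom phase & $\omega<\W_x$ and $\tau=\tau_\omega(x)$\\\hline
transition points & $\omega=\W_x$ and $\tau=\tau_\omega(x)$\\\hline
Gaussian phase & $\omega=\W_x$ and $\tau_\omega(x)<\tau<\tau_w(x)$ for some $w<\W^\circ_x$
\end{tabular}
\end{center}
In each case the limit shape equals $\ell_\omega(\tau,x)$, and we call $\omega$ the \emph{current} at $(\tau,x)$.

\begin{remark}\label{rmk:phases}
The three phases cover all points under the edge if $\Phi_2(w\mid x)\to\infty$ as $w\uparrow\W^\circ_x$, for instance if $\xi$ is piecewise Lipschitz. This divergence is taken for granted in \cite{BP}, but it fails for $\xi(y)=1+|y-y_0|^{1/4}$. We do not need it, and we say nothing about the remaining points.
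\end{remark}

\subsection{Asymptotic fluctuations}
For $\omega$ admissible at $x>0$ and $v\in\R$ define
\[
X^\omega(x,v)=\frac{\lambda\ell_\omega(\tau,x)-h(\lambda\tau,x)}{\lambda^{1/3}},\qquad \tau=\tau_\omega(x)+\frac{2v}{\omega\lambda^{1/3}} .
\]
For points of the Gaussian phase with current $\omega$ define
\[
Y^\omega(x,\theta)=\frac{\lambda\ell_\omega(\tau,x)-h(\lambda\tau,x)}{\lambda^{1/2}},\qquad \tau=\tau_\omega(x)+\frac\theta\omega,\quad\theta>0 .
\]

\begin{definition}[Limit fields]
Let $\LL$ be a directed landscape, and let $\beta_b$ be independent two-sided Brownian motions of variance $2$, one for each critical site. Let $\delta_u$ be the function equal to $0$ at $u$ and to $-\infty$ elsewhere. Set $\hh^\omega(0,\cdot)=\delta_0$. If no critical site lies in $(x',x'')$, set
\[
\hh^\omega(x'',v)=\sup_{u\in\R}\big\{\hh^\omega(x'+,u)+\LL(u,\gamma_\omega(x');v,\gamma_\omega(x''))\big\}.
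\]
Here $\hh^\omega(x+,\cdot)=\hh^\omega(x,\cdot)$ unless $x=b$ is critical, in which case
\[
\hh^\omega(b+,v)=\sup_{u\le v}\big\{\hh^\omega(b,u)+\beta_b(v)-\beta_b(u)\big\}.
\]
Next let $\bar\beta_1,\bar\beta_2,\dots$ be independent standard Brownian motions. If $[0,x)$ contains $n\ge1$ critical sites, set
\[
\mathfrak y^\omega(x,\theta)=\max_{0=\theta_0\le\dots\le\theta_n=\theta}\ \sum_{k=1}^n\big(\bar\beta_k(\theta_k)-\bar\beta_k(\theta_{k-1})\big).
\]
\end{definition}
In the Tracy--Widom phase there are no critical sites, and $\hh^\omega(x,v)=\LL(0,0;v,\gamma_\omega(x))$ is the narrow wedge KPZ fixed point.

\begin{theorem}\label{thm:main}
Let $\omega_1,\dots,\omega_k$ be distinct labels. As $\lambda\to\infty$,
\[
\big(X^{\omega_i},Y^{\omega_i}\big)_{i=1}^k\ \longrightarrow\ \big(\hh^{\omega_i},\mathfrak y^{\omega_i}\big)_{i=1}^k
\]
in finite-dimensional distributions, and all the fields on the right are independent. In $X^\omega(x,v)$ one may replace $v$ by $v_\lambda\to v$. One may also replace $x$ by $x_\lambda\to x$, provided that $x$ is a continuity point of $\xi$ and is not a roadblock.
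\end{theorem}

\begin{corollary}[Airy process in space]
Let $(\tau,x)$ be in the Tracy--Widom phase with current $\omega$, let $x$ be a continuity point of $\xi$ which is not a roadblock, and let $\gamma=\gamma_\omega(x)$. With $x_v=x+2v\lambda^{-1/3}/\phi_2(\omega/\xi(x))$, in finite-dimensional distributions,
\[
\lambda^{-1/3}\big(\lambda\ell_\omega(\tau,x_v)-h(\lambda\tau,x_v)\big)\longrightarrow\gamma^{1/3}\mathrm{Airy}_2(\gamma^{-2/3}v)-v^2/\gamma .
\]
\end{corollary}
Indeed, the left side is $X^\omega(x_v,v_\lambda)$ with $v_\lambda\to-v$.

\subsection{Traffic jams}
At a fixed time the current is nonincreasing in $x$. A jam at $x_*$ is produced by a roadblock at $x_*$, or by a slow interval starting at $x_*$, whose speed is less than the current at $(\tau,x_*)$. All currents to the right of $x_*$ are at most this speed, so they differ from all currents to the left.

\begin{corollary}
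The normalized heights at points with pairwise distinct currents are asymptotically independent, whatever their phases. In particular, at time $\lambda\tau$ the normalized heights at finitely many locations $x\le x_*$ are asymptotically independent of those at finitely many locations $x>x_*$, for a jam of either kind.
\end{corollary}

\section{From the exponential model to tandem queues}\label{sec:queues}

Throughout, $(z;q)_n=\prod_{j<n}(1-zq^j)$ and $K=\lceil\log^2\lambda\rceil$. Constants $c,C$ do not depend on $\lambda$.

\subsection{Servers and media}
A \emph{path} is a nondecreasing right-continuous function $\R\to\Z$ with finitely many jumps. A jump of size $k$ counts as $k$ consecutive unit jumps.

A \emph{server} $(a,\nu)$, with speed $a>0$ and $\nu\in[0,1)$, turns an input path $A$ into a random output $A'\le A$. Its queue $\eta=A-A'$ vanishes near $-\infty$. The output jumps at rate $a(1-q^\eta)$. In addition, at each unit jump of $A$ the output jumps with probability $\nu q^\eta$, and otherwise $\eta$ grows by one.

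A \emph{continuum piece} is an interval of locations $y$. As $y$ moves through it, each unit jump of the current path is captured at rate $\lambda\,dy$. A capture starts a \emph{busy period}: a server with $a=\xi(y)$ and $\nu=1$ is run from $\eta=1$ until $\eta=0$, and its output replaces the path. On paths with $n$ jumps, the server $(\xi(y),e^{-\lambda\Delta y})$ agrees with this generator up to $O(\lambda^2n^2\Delta y^2)$. So a continuum piece is a limit in total variation of tandems of servers.

A \emph{medium} $\mm$ is a finite concatenation of servers and continuum pieces. We put
\[
\gm(w)=\prod_{\text{servers}}\frac{(\nu w/a;q)_\infty}{(w/a;q)_\infty}\cdot\exp\Big\{\lambda\int\phi_0(w/\xi(y))\,dy\Big\}.
\]
This is compatible with the limit just described.

Let $A_y(s)=h(s,y)$, and let $A_{y+}(s)$ count the particles in $(y,\infty)$. Flights are memoryless, so $y\mapsto A_y$ is a Markov process: $A_{x''}$ is the output from $A_{x'}$ of the medium $[x',x'')$, that is, of this continuum piece with the servers $(\xi(b),p(b))$ inserted at its sites. This is also the content of \cite[Proposition 3.4]{BP}, whose half-continuous vertex model is a tandem of servers. We write $\F_y$ and $\F_{y+}$ for the randomness used in $[0,y)$ and $[0,y]$.

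A server can be driven by a Poisson clock $S$ of rate $a$, each ring being used with probability $1-q^\eta$. On a time interval of length at most $\lambda^2$, with probability $1-o(1)$ no ring is wasted while $\eta>K$. Consider the last time before $s$ at which $\eta\le K$. For an input with unit jumps this gives, simultaneously for all $s$ in the interval,
\begin{equation}\label{reflect}
A'(s)\ge\inf_{s'\le s}\{A(s')+S(s)-S(s')\}-K-1 .
\end{equation}
If $\nu=0$, then $A'(s)$ is also at most this infimum.

\subsection{Duality}
For paths $A,B$ let $b_k=\inf\{s:B(s)\ge k\}\in[-\infty,\infty)$ and
\begin{equation}\label{Theta}
\Theta(A,B)=\prod_{k\le B(+\infty)}\big(1-q^{A(b_k)-k+1}\big).
\end{equation}
If $A\ge B$, all factors lie in $(0,1)$. Otherwise the least $k$ with $A(b_k)<k$ gives a zero factor. So each factor may be replaced by its positive part.

The \emph{dual server} runs backward in time and turns $B$ into $B'\ge B$. Its queue $\zeta=B'-B$ vanishes near $+\infty$. As time decreases, $B'$ steps down at rate $a(1-q^\zeta)$, and it follows each unit down step of $B$ with probability $\nu q^\zeta$. The dual of a medium applies the dual pieces in the opposite order.

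\begin{theorem}\label{thm:duality}
For any medium and any paths $A,B$, with output $A'$ and dual output $B'$,
\[
\E\,\Theta(A',B)=\E\,\Theta(A,B')=:Z_\mm(A,B).
\]
\end{theorem}

\begin{proof}
It suffices to treat one server. Put
\[
c_k(U)=\prod_{j<k}\frac{U-\nu q^j}{1-\nu q^j},\qquad d_k(V)=q^k\prod_{j<k}\frac{1-Vq^j}{1-q^{j+1}},\qquad
R_G(\eta,\zeta)=\sum_{k=0}^{\zeta}c_k(q^{-\eta})\,d_k(q^{-\zeta})\,q^{kG}.
\]
Then $R_G(\eta,0)=1$, and $R_G(0,\zeta)=(q^{G-\zeta+1};q)_\zeta$ by the finite $q$-binomial theorem. We claim that
\begin{align}
R_G(\eta,\zeta)&=\nu q^\eta R_{G+1}(\eta,\zeta)+(1-\nu q^\eta)R_{G+1}(\eta+1,\zeta),\label{RA}\\
(1-q^{G+1-\eta})R_G(\eta,\zeta)&=\nu q^\zeta(1-q^{G+1-\zeta})R_{G+1}(\eta,\zeta)+(1-\nu q^\zeta)R_{G+1}(\eta,\zeta+1),\label{RB}
\end{align}
and
\begin{equation}\label{RS}
(1-q^\eta)\big[R_G(\eta-1,\zeta)-R_G(\eta,\zeta)\big]=(1-q^\zeta)\big[(1-q^{G+1-\zeta})R_G(\eta,\zeta-1)-R_G(\eta,\zeta)\big].
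\end{equation}
We compare coefficients of $q^{kG}$, $k\ge1$, with $U=q^{-\eta}$ and $V=q^{-\zeta}$. Identity \eqref{RA} follows from $q^k(U-\nu)c_k(U/q)=(U-\nu q^k)c_k(U)$. Since $(U-\nu q^{k-1})c_{k-1}=(1-\nu q^{k-1})c_k$, identity \eqref{RB} reduces to
\[
(q^{-k}-\nu/V)\,d_k(V)-(1-\nu/V)\,d_k(V/q)=q^{1-k}(1-\nu q^{k-1})\,d_{k-1}(V).
\]
This follows from $(1-q^k)d_k(V)=q(1-Vq^{k-1})d_{k-1}(V)$ and $(1-q^k)d_k(V/q)=(q-V)d_{k-1}(V)$. In \eqref{RS} both coefficients equal $(1-U)(1-q^k)c_{k-1}(U)d_k(V)/(1-\nu q^{k-1})$. To see this, use
\[
c_k(qU)-c_k(U)=-\frac{U(1-q^k)}{1-\nu q^{k-1}}\,c_{k-1}(U),
\]
together with $(1-V)d_k(qV)=(1-Vq^k)d_k(V)$ and $q(1-V)d_{k-1}(qV)=(1-q^k)d_k(V)$.

Order the unit jumps of $A$ and $B$ in time, with those of $A$ first at ties, and let $G=A-B$. In \eqref{Theta}, a jump of the lower path contributes $1-q^{\text{gap}}$, the gap being measured just before that jump. Let $F_s(\eta)$ be the expected product of the factors of $\Theta(A',B)$ from jumps after $s$, given $\eta(s)=\eta$. Let $\hat F_s(\zeta)$ be the expected product of the factors of $\Theta(A,B')$ from jumps after $s$, on the event $\zeta(s)=\zeta$. Then
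\[
F_s(\eta)=\sum_\zeta\hat F_s(\zeta)\,R_{G(s)}(\eta,\zeta).
\]
Indeed, both sides equal $1$ for large $s$. As $s$ decreases, equality is preserved at jumps of $A$ by \eqref{RA}, at jumps of $B$ by \eqref{RB}, and between jumps by \eqref{RS}. For $s$ before all jumps of $A$ and $B$ we get
\[
\E\,\Theta(A',B)=(q^{G+1};q)_\infty F_s(0)=\sum_\zeta\hat F_s(\zeta)(q^{G-\zeta+1};q)_\infty=\E\,\Theta(A,B').\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:props}
\begin{enumerate}
\item[(a)] $Z_\mm(A,B)$ is nondecreasing in $A$, nonincreasing in $B$, and invariant under common shifts of time and height.
\item[(b)] $1-Z_\mm(\min_iA_i,\max_jB_j)\le\sum_{i,j}\big(1-Z_\mm(A_i,B_j)\big)$.
\item[(c)] If $B(+\infty)-A(-\infty)\le\lambda^2$ and $\lambda$ is large, then
\[
\Pp(A'\ge B+K)-\lambda^{-10}\le Z_\mm(A,B)\le\Pp(A'\ge B),
\]
and the same holds with $(A,B')$ in place of $(A',B)$.
\end{enumerate}
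\end{lemma}
\begin{proof}
By \eqref{Theta}, $\Theta$ is monotone in each argument, and
\[
\Theta(A_1\wedge A_2,B)\ge\Theta(A_1,B)\Theta(A_2,B),\qquad \Theta(A,B_1\vee B_2)\ge\Theta(A,B_1)\Theta(A,B_2).
\]
Use the dual formula for statements about $A$, and the forward formula for statements about $B$. For (c), $A\ge B+K$ implies $1-\Theta(A,B)\le\sum_kq^{A(b_k)-k+1}\le(\lambda^2+K+C)q^K$.
\end{proof}

From now on $A$ may increase to $+\infty$ or take that value, and $B$ may likewise tend to $-\infty$ or take that value. We set $Z_\mm(A,B)=\lim_nZ_\mm(A\wedge n,B\vee(-n))$, an increasing limit. The properties above pass to this limit. The \emph{wedges} are $A^{s,m}$, equal to $m$ before time $s$ and to $+\infty$ from then on, and $B^{s,m}$, equal to $-\infty$ before $s$ and to $m$ from then on. In the model, $A_0=A^{0,0}$. A server with $\nu=0$ turns a wedge into a Poisson process.

\subsection{A tail bound}
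The next lemma uses the change of measure of Rains \cite{Rai} and of Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}.

\begin{lemma}\label{lem:wedge}
If $qw_2<w_1<w_2$, and all speeds in $\mm$ are bounded below by a number larger than $w_2$, then
\[
1-Z_\mm(A^{s_1,m_1},B^{s_2,m_2})\le\frac1{1-q}\Big(\frac{w_2}{w_1}\Big)^{m_2-m_1}e^{-(w_2-w_1)(s_2-s_1)}\frac{\gm(w_2)}{\gm(w_1)} .
\]
\end{lemma}
\begin{proof}
Take $s_1=m_1=0$, $s_2=t$ and $z=w_2/w_1$. For all $j\in\Z$ we have $1-(q^{j+1};q)_\infty\le z^{-j}/(1-q)$. This settles $t<0$, since $\gm$ is increasing. Let $t\ge0$, and let $P$ be a Poisson process of rate $w_2$ started at time $0$. As $P\le A^{0,0}$, it is enough to bound $1-\E Z_\mm(P,B^{t,m_2})$, and we may assume that $\mm$ is a finite tandem.

Under Poisson input of rate $w_1$, the queue of a server is a birth and death chain with reversible law proportional to $(w_1/a)^\eta(\nu;q)_\eta/(q;q)_\eta$. By reversibility (Burke's argument), the stationary output is Poisson and its past is independent of the present queue. So the product of these laws is stationary for the tandem. By the $q$-binomial theorem, the total queue length $Q$ satisfies $\E z^Q=\gm(w_2)/\gm(w_1)$.

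Start the queues from this law instead of from zero. For a given input, a longer initial queue lowers the output of a server. By Lemma \ref{lem:props}(a), applied one server at a time, the change can only decrease $\E Z_\mm$. The output is now $P(t)-Q(t)$. The law of $P$ on $[0,t]$ has density $z^{P(t)}e^{-(w_2-w_1)t}$ with respect to rate $w_1$. Hence $\E z^{Q(t)-P(t)}=e^{-(w_2-w_1)t}\gm(w_2)/\gm(w_1)$.
\end{proof}

\section{One-point asymptotics}\label{sec:onepoint}

\subsection{Setup}
For $\mathbf b\in\R^n$, $n\ge0$, the BBP distribution function $F_{\mathbf b}(r)$ \cite{BBP} is $\det(1-\mathsf K)_{L^2(r,\infty)}$, where
\[
\mathsf K(x,y)=\frac1{(2\pi\ii)^2}\iint\frac{e^{w^3/3-z^3/3-wx+zy}}{w-z}\prod_{i=1}^n\frac{b_i-z}{b_i-w}\,dw\,dz .
\]
Here $w$ runs from $e^{-\pi\ii/3}\infty$ to $e^{\pi\ii/3}\infty$ to the left of all $b_i$, and $z$ runs from $e^{-2\pi\ii/3}\infty$ to $e^{2\pi\ii/3}\infty$ to the left of $w$. The theorem of \cite{BP} covers $\mathbf b=0$ and fixed data. We need general $\mathbf b$ and data depending on $\lambda$.

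\begin{proposition}\label{prop:onepoint}
Let $\omega=\omega_\lambda\in[c,1/c]$. Let $\mm=\mm_\lambda$ be a continuum piece of length $N/\lambda$, $N\to\infty$, with speeds in $[\omega+c,1/c]$, together with boundedly many servers placed inside it or at its ends. With integrals over the piece, put
\[
s=\frac\lambda\omega\int\phi_2\Big(\frac\omega\xi\Big),\qquad m=\lambda\int(\phi_2-\phi_1)\Big(\frac\omega\xi\Big),\qquad \varrho^3=\frac\lambda2\int(\phi_3-\phi_2)\Big(\frac\omega\xi\Big).
\]
Suppose that $n$ servers have speeds $\omega(1+(b_i+o(1))/\varrho)$ and $\nu\le1-c$, and that the others have speeds at least $\omega+c$. Then $Z_\mm(A^{0,0},B^{s,\lfloor m-r\varrho\rfloor})\to F_{\mathbf b}(r)$.
\end{proposition}

The proof starts from \cite[Theorem 2.14]{BP}. Let $\mathcal C_a$ consist of the two rays leaving $a$ at angles $\pm\pi/4$, oriented downward. If $h$ is the height at time $s$ behind the medium $[0,x)$ of an exponential jump model, and $0<a<\W_x$, then for real $m'$
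\begin{equation}\label{Fred}
\E\frac1{(-q^{h-m'};q)_\infty}=\det(1+\mathcal K)_{L^2(\mathcal C_a)},
\end{equation}
where the reference measure is $dw/2\pi\ii$ and
\[
\mathcal K(w,w')=-\frac1{2\pi\ii}\int_{D_w}\frac{\pi\,q^{-m'\mathsf u}}{\sin\pi\mathsf u}\,\frac{e^{-sw}\gm(w)}{e^{-sz}\gm(z)}\,\frac{d\mathsf u}{z-w'},\qquad z=q^{\mathsf u}w .
\]
The contour $D_w$ goes upward and is vertical far from the real axis. The integers to its right are exactly the positive ones, and $z$ lies to the left of $\mathcal C_a$ whenever $\mathsf u$ is on $D_w$ or to its right.

\subsection{Steep contours}
Let $G(w)=-sw+m\log w+\lambda\int\phi_0(w/\xi)$. Then $G=\lambda\int\sum_{j\ge0}G_{q^{-j}\xi(y)}\,dy$, where
\[
G_a(w)=\frac w{a-w}-\frac{a(a+\omega)}{(a-\omega)^3}\,w+\frac{2a\omega^2}{(a-\omega)^3}\log w
\]
has a double critical point at $\omega$. The contours below are those of \cite[Sections 4.3 and 4.4]{BP}, whose treatment of the residues follows \cite{Bar}. We give a short verification by hand.

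\begin{lemma}\label{lem:steep}
Let $a>\omega$. In the upper half plane, $\Re G_a$
\begin{enumerate}
\item[(i)] strictly increases with $\arg w$ on circles centered at $0$, in the region $\Re w\le\omega$;
\item[(ii)] strictly decreases along rays from $0$, in the sector $\frac\pi4\le\arg(w-\omega)\le\frac\pi2$;
\item[(iii)] strictly decreases along $\mathcal C_\omega$ away from $\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
With $w=\omega+(a-\omega)p$ and $\kappa=\omega/(a-\omega)$,
\[
wG_a'(w)=(1+\kappa)\big[(1+\kappa)U+\kappa V\big],\qquad U=\frac p{(1-p)^2}-p,\qquad V=\frac{p^2}{1-p}.
\]
Write $p=x+\ii y$ with $y>0$, and $D=|1-p|^2$. If $x\le0$, then $D>1$ and
\begin{equation}\label{ImV}
\Im U=y\Big(\frac{1-|p|^2}{D^2}-1\Big)<0,\qquad \Im V=\frac{y(2x-|p|^2)}D<0 .
\end{equation}
The angular derivative of $\Re G_a$ is $-\Im(wG_a')$, so (i) follows. If $0\le x\le y$, then
\[
D\Re V=x^2-y^2-x|p|^2<0,\qquad D^2\Re U=xD(1-D)-2y^2<0 .
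\]
In the second inequality, if $D<1$ we use $D(1-D)<1-D<2x$. This gives (ii). For (iii) take $p=t(1+\ii)$. The derivative along the ray has the sign of
\begin{multline*}
\Re\big[p^3\big((2-p)+\kappa(3-2p)\big)(\kappa+\bar p)(1-\bar p)^2\big]\\
=-2t^3\big[(\kappa^2+2t^2)(3-4t+2t^2)+2\kappa(1-t+t^2)+2\kappa t^2(3-6t+4t^2)\big].
\end{multline*}
None of the three quadratics in $t$ has a real root.
\end{proof}

\subsection{Proof of Proposition \ref{prop:onepoint}}
We may assume that $\mm$ comes from an exponential jump model. To arrange this, prepend a very fast server with $\nu=0$, make the other vanishing $\nu$'s slightly positive, and move the servers from the ends slightly inside. At fixed $\lambda$ these changes alter $Z_\mm$ by an arbitrarily small amount. For the first change this holds because the new input tends to the wedge, while the dual output almost surely has no jump at time $0$. The hypotheses and the values of $s,m,\varrho$ are preserved. Now $Z_\mm=\E(q^{h-\lfloor m'\rfloor+1};q)_\infty$ with $m'=m-r\varrho$. So it suffices to show that \eqref{Fred} tends to $F_{\mathbf b}(r)$ for all $r$, as this gives convergence in law of $(m-h)/\varrho$.

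\emph{Step 1. Estimates for $G$.} We have $N\asymp\varrho^3$. Write $w=\omega(1+\tilde w/\varrho)$, and similarly for $w'$ and $z$. Then $G(w)-G(\omega)\to\tilde w^3/3$ locally uniformly. For $|w|\ge\omega/2$ on or to the left of $\mathcal C_\omega$,
\begin{equation}\label{Lip}
|G'(w)|\le CN\min(1,|w-\omega|^2).
\end{equation}
In the next three estimates, the terms of $G$ with $j\ge1$ have the right sign by Lemma \ref{lem:steep}. The gain comes from the terms with $j=0$, for which $a$ ranges over a compact set.

First, (iii), the Taylor expansion at $\omega$ and the linear growth at infinity give
\begin{equation}\label{E1}
\Re(G(w)-G(\omega))\le-cN\min(|w-\omega|^3,|w-\omega|),\qquad w\in\mathcal C_\omega .
\end{equation}
Second,
\begin{equation}\label{E2}
\Re(G(w)-G(z))\le-cN|w|,\qquad w\in\mathcal C_\omega,\quad z=\theta w,\quad 0<\theta\le\sqrt q,\quad|z|\ge\omega .
\end{equation}
Indeed, if $\Re z\ge\omega$, then $\Re G_a(w)<\Re G_a(z)$ by (ii). Otherwise let $z_1$ be the point with $\Re z_1=\omega$ and $|z_1|=|z|$ in the same half plane. Go from $w$ along $\mathcal C_\omega$ to the ray through $z_1$, then along this ray to $z_1$, then along the circle to $z$. By (iii), (ii) and (i), $\Re G_a$ increases all the way. Compactness gives \eqref{E2} for bounded $w$, and the linear term of $G_a$ gives it for large $w$.

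Third, fix $L>\max|b_i|+1$. If $1-3L/\varrho\le|z|/\omega\le1-2L/\varrho$, then by \eqref{ImV} the angular derivative of $\Re G$ is at least $c\varrho^2\sin(\arg z)$ in the upper half plane. Hence
\begin{equation}\label{E3}
\Re(G(z)-G(\omega))\ge c|\tilde z|^2-C .
\end{equation}

\emph{Step 2. Bound on the kernel.} Take $a=\omega(1-L/\varrho)$ in \eqref{Fred}. Move $D_w$ to the vertical line on which $|z|$ is a constant in the range of \eqref{E3}. We choose this constant so that the line stays at distance at least $c/\varrho$ from $\Z$, and we take $|z|=\omega(1-2L/\varrho)$ when $|w|\le\omega/\sqrt q$. The move collects residues at the $O(\log(2+|w|))$ points $z=q^kw$, $k\ge1$, which lie outside the circle.

The integrand is $e^{G(w)-G(z)}$ times $\pi/((z-w')\sin\pi\mathsf u)$, times $(w/z)^{-r\varrho}$ and the server factors. The product of the last two is at most $C(1+|\tilde z|)^ne^{C|\tilde w|}$ in modulus. By \eqref{Lip}, shifting the vertex from $\omega$ to $a$ costs $C\min(1+|\tilde w|^2,\varrho^2)$ in \eqref{E1}, and $C\varrho^2$ in \eqref{E2}. At a residue, $|\tilde w|\asymp\varrho|w|$ and $|z-w'|\ge c$. So the residues add up to $O(e^{-c\varrho^2|\tilde w|})$.

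On the line we have $|z-w'|\ge c/\varrho$ and $|\sin\pi\mathsf u|\ge ce^{\pi|\Im\mathsf u|}/\varrho$. By \eqref{E3}, the integral of $(1+|\tilde z|)^n|e^{G(\omega)-G(z)}|$ over one period in $\mathsf u$ is $O(1/\varrho)$. Altogether,
\[
|\mathcal K(w,w')|\le C\varrho\,e^{-|\tilde w|}.
\]

\emph{Step 3. The limit.} For fixed $\tilde w,\tilde w'$, the periods not containing $\Im\mathsf u=0$ contribute $O(1)$, since the sine is bounded below there. In the central period dominated convergence gives
\[
\frac\omega\varrho\,\mathcal K(w,w')\to-\frac1{2\pi\ii}\int_{-2L+\ii\infty}^{-2L-\ii\infty}e^{\tilde w^3/3-\tilde z^3/3+r(\tilde z-\tilde w)}\prod_{i=1}^n\frac{b_i-\tilde z}{b_i-\tilde w}\,\frac{d\tilde z}{(\tilde z-\tilde w)(\tilde z-\tilde w')} .
\]
By Step 2 and Hadamard's inequality, the Fredholm series converges to that of this kernel. The latter equals $F_{\mathbf b}(r)$ by \cite[Lemma C.2]{BCF}. \qed

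\section{Fluctuations along one characteristic}\label{sec:one}

\subsection{Scaling and tails}
Fix $\omega$ and drop it from the notation. Put $\sigma=\lambda^{1/3}$, $s_x=\lambda\tau_\omega(x)$ and $m_x=\lambda\ell_\omega(\tau_\omega(x),x)$. A path at location $x$ is rescaled as
\[
A^\sharp(u)=\sigma^{-1}\big(m_x+2\sigma^2u-A(s_x+2\sigma^2u/\omega)\big),
\]
so that $X(x,\cdot)=A_x^\sharp$. We only consider $u$ in the \emph{window} where the time argument lies in $(-\lambda^{3/2},\lambda^{3/2})$.

Fix a medium $\mm=[x',x'')$, possibly without the site $x'$, with $\omega$ admissible at $x''$. Let $\gamma=\gamma_\omega(x'')-\gamma_\omega(x')>0$. Call $\mm$ \emph{noncritical} if it contains no critical site. For $f,g:\R\to[-\infty,\infty)$, let $A_f$ be the largest nondecreasing integer-valued function with $A_f^\sharp\ge f$ in the window at $x'$. Let $B_g$ be the smallest one with $-B_g^\sharp\ge g$ in the window at $x''$. Make both right-continuous, and set
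\[
Z_\lambda(f,g)=Z_\mm(A_f,B_g),\qquad \Ss(f,g)=\sup_{u,v}\{f(u)+\LL(u,0;v,\gamma)+g(v)\}.
\]
By Lemma \ref{lem:props}, $1-Z_\lambda$ is nondecreasing and subadditive under maxima in each argument. Constants can be moved between $f$ and $g$ at a cost of $O(1/\sigma)$.

\begin{lemma}\label{lem:BBP}
Add servers with $\nu=0$ and speeds $\omega(1+b_i/\sigma)$ at the ends of $\mm$, and append to $\mathbf b$ a zero for each critical site of $\mm$. If $u_\lambda\to u$, $v_\lambda\to v$ and $d=v-u$, then for the enlarged medium
\begin{equation}\label{BBPlaw}
Z_\lambda(\delta_{u_\lambda}-r,\delta_{v_\lambda})\to F_{\gamma^{1/3}(\mathbf b-d/\gamma)}\big(\gamma^{-1/3}(r+d^2/\gamma)\big).
\end{equation}
The endpoint $x''$ may depend on $\lambda$ as in Theorem \ref{thm:main}.
\end{lemma}
\begin{proof}
Apply Proposition \ref{prop:onepoint} with the label $\omega'$ for which $s$ equals the time between the two wedges. By Taylor expansion, $\omega'=\omega(1+(d+o(1))/(\gamma\sigma))$ and $\varrho\sim\gamma^{1/3}\sigma$. The value of $m$ exceeds $m_{x''}-m_{x'}+2\sigma^2(v_\lambda-u_\lambda)$ by $\sigma(d^2/\gamma+o(1))$.
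\end{proof}

\begin{lemma}\label{lem:tail}
Let $f_i=\sup_{[i,i+1]}f$ and $g_j=\sup_{[j,j+1]}g$. If $\mm$ is noncritical, then for every $M$ and all large $\lambda$,
\[
1-Z_\lambda(f,g)\le C_M\sum_{i,j\in\Z}e^{f_i+g_j-M|j-i|}.
\]
For any $\mm$ the same holds with $3(j-i)+|j-i|/2$ in place of $-M|j-i|$.
\end{lemma}
\begin{proof}
By subadditivity we may take $f$ and $g$ constant on $[i,i+1]$ and $[j,j+1]$, and $-\infty$ elsewhere. Fix $\theta\in\R$. A Poisson process of rate $a=\omega e^{(|\theta|+3)/\sigma}$, started at $u=i$ from rescaled height $f_i+C$, stays below $A_f$ with probability at least $1/2$. The same applies to $B_g$, backward from $v=j+1$. Thus $1-Z_\lambda(f,g)$ is at most $4(1-Z)$, where $Z$ refers to two wedges and to $\mm$ with a server $(a,0)$ added at each end.

Apply Lemma \ref{lem:wedge} with $w_1=\omega e^{\theta/\sigma}$ and $w_2=\omega e^{(\theta+1)/\sigma}$. The servers contribute a bounded factor. So does the continuum piece together with the shifts $s_{x''}-s_{x'}$ and $m_{x''}-m_{x'}$, because $\omega$ is a double critical point of $G$. What remains is
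\[
C\exp\big\{f_i+g_j-(j+1-i)(2\theta+1+O(1/\sigma))\big\}.
\]
Take $\theta=M$ or $\theta=-M-1$ according to the sign of $j-i$. If there are critical sites, take $\theta=-2$, so that $w_2<\omega$.
\end{proof}

Apply the last bound to $[0,x)$ with $f=\delta_0$, and use Lemma \ref{lem:props}(c). For fixed $x$ we get, in the window,
\begin{equation}\label{envelope}
X(x,u)\le C_\lambda+3u+|u|,\qquad\text{with $C_\lambda$ random and tight.}
\end{equation}

\subsection{Brownian boundary data}
Let $\Lambda_{\mathbf b}$ be the last passage process across $n$ Brownian lines with drifts $-2b_i$, defined in \eqref{Lambda}.

\begin{proposition}\label{prop:lines}
Let $\mm$ be noncritical, and let $u_\lambda\to u$, $v_\lambda\to v$. For independent $\Lambda_{\mathbf b}$, $\Lambda'_{\mathbf b'}$ and every $r$,
\[
\E Z_\lambda\big(\Lambda_{\mathbf b}(\cdot-u_\lambda)-r,\ \Lambda'_{\mathbf b'}(v_\lambda-\cdot)\big)\to\Pp\big(\Ss(\Lambda_{\mathbf b}(\cdot-u),\Lambda'_{\mathbf b'}(v-\cdot))\le r\big).
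\]
\end{proposition}
\begin{proof}
Feed the wedge at $u_\lambda$ into servers $(\omega(1+b_i/\sigma),0)$, and let $f^\lambda$ be the rescaled output on $[u_\lambda,\infty)$. Obtain $g^\lambda$ from the wedge at $v_\lambda$ and dual servers with parameters $\mathbf b'$. By duality, $\E Z_\lambda(f^\lambda-r,g^\lambda)$ is the left side of \eqref{BBPlaw} for $\mathbf b\cup\mathbf b'$. By Lemma \ref{lem:DLBBP}, it converges to the stated limit, which is continuous in $r$.

By \eqref{reflect} and its converse, $f^\lambda$ is within $O(K/\sigma)$ of the last passage process across the rescaled clocks. These clocks converge to Brownian motions of variance $2$ and drifts $-2b_i$, and they are bounded by $C(1+|u|)$ with tight $C$. So we may couple $f^\lambda$ with $\Lambda_{\mathbf b}(\cdot-u_\lambda)$ so that they are uniformly close on compact sets and have a common linear bound. The same holds for $g^\lambda$.

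The first arguments live on a right half line and the second on a left half line. Hence, by Lemma \ref{lem:tail} with $M$ large, restricting both to $[-L,L]$ changes $\E Z_\lambda$ by an amount which vanishes as $\lambda\to\infty$ and then $L\to\infty$. After this restriction, monotonicity compares the two expectations up to an arbitrarily small shift of $r$.
\end{proof}

\subsection{General inflow}
Let $\UC$ be the space of upper semicontinuous functions, with hypograph convergence. Thus $f_\lambda\to f$ means that $\limsup f_\lambda(u_\lambda)\le f(u)$ for all $u_\lambda\to u$, and that $f_\lambda(u_\lambda)\to f(u)$ for some such sequence.

\begin{theorem}\label{thm:inflow}
Let $\mm$ be noncritical. Let $f_\lambda\to f$ and $g_\lambda\to g$ in $\UC$, with $f,g\not\equiv-\infty$. Assume that $f_\lambda(u)\le C(1+|u|)$, that $g_\lambda\le C$, and that $g_\lambda=-\infty$ outside a fixed compact set. Then
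\begin{equation}\label{conv}
Z_\lambda(f_\lambda-r,g_\lambda)\to\Pp(\Ss(f,g)\le r)
\end{equation}
at every continuity point $r$ of the right side.
\end{theorem}
\begin{proof}
Both sides are monotone in $r$, so we may discard countably many $r$ whenever convenient. Let $\mathcal N$ be the class of continuous $f$ with $-C(1+|u|)\le f(u)\le C-|u|$ for some $C$. A \emph{spike} is a sequence $\delta_{u_\lambda}+\mathrm{const}$ with $u_\lambda$ convergent.

\emph{Step 1: each argument is a spike or a fixed function in $\mathcal N$.} Let $f\in\mathcal N$, and fix $L$ and $\eps$. Lemma \ref{lem:mixture} gives a random $\hat f$, supported on $[-L-1,\infty)$, such that with probability at least $1-\eps$,
\[
\hat f\le f+\eps\ \text{ on }\R,\qquad \hat f\ge f-\eps\ \text{ on }[-L,L].
\]
Its law is a finite signed mixture of the laws of $\Lambda_{\mathbf b}(\cdot+L+1)-R$. Choose an independent $\hat g$ in the mirror image way. A spike needs no approximation, since $\Lambda_\emptyset=\delta_0$. Integrating Proposition \ref{prop:lines} against the signed measures and using bounded convergence, we get
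\[
\E Z_\lambda(\hat f-r,\hat g)\to\Pp(\Ss(\hat f,\hat g)\le r).
\]
By Lemma \ref{lem:tail}, the parts of $f$ and $g$ outside $[-L,L]$ contribute $o_L(1)$ to $1-Z_\lambda$. Monotonicity and subadditivity therefore give
\[
\E Z_\lambda(\hat f-r+3\eps,\hat g)-2\eps-o_L(1)\le Z_\lambda(f-r,g)\le\E Z_\lambda(\hat f-r-3\eps,\hat g)+2\eps .
\]
Also $\Ss(\hat f,\hat g)\to\Ss(f,g)$ in probability as $\eps\to0$ and $L\to\infty$, by \eqref{shape}. This proves \eqref{conv}.

\emph{Step 2: finite maxima of spikes.} Let $f_\lambda=\max_if^i$, where $f^i$ is a spike of height $r_i$ near $u_i$, and let $g$ be as in Step 1. For large $\lambda$, $f^i$ lies below $f^{i,M}(u)=r_i+M^{-1}-M|u-u_i|\in\mathcal N$. Put $f^M=\max_if^{i,M}$. The dual form of Lemma \ref{lem:props}(c) expresses $Z_\lambda$ through the events that $A_{f^i}$, or $A_{f^{i,M}}$, lies above the dual output. A union bound over $i$ gives
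\[
0\le Z_\lambda(f_\lambda-r,g)-Z_\lambda(f^M-r,g)\le\sum_i\big[Z_\lambda(f^i-r-\eps,g)-Z_\lambda(f^{i,M}-r+\eps,g)\big]+o(1).
\]
Step 1 applies to every term except $Z_\lambda(f_\lambda-r,g)$. By continuity of $\LL$ and \eqref{shape}, the suprema $\Ss$ for $f^{i,M}$ and $f^M$ decrease to those for the limiting spikes. Letting $M\to\infty$ and $\eps\to0$ proves \eqref{conv}. Now repeat the argument in the second variable, with the forward form of Lemma \ref{lem:props}(c). This proves \eqref{conv} when both arguments are finite maxima of spikes.

\emph{Step 3: the general case.} There are finite maxima of spikes below $f_\lambda$ and $g_\lambda$ whose limiting suprema increase to $\Ss(f,g)$. So Step 2 gives $\limsup Z_\lambda\le\Pp(\Ss(f,g)\le r)$.

For the other bound, Lemma \ref{lem:tail} lets us restrict $f_\lambda$ to $[-L,L]$ at a cost $o_L(1)$. Choose functions in $\mathcal N$ which are strictly larger than $f|_{[-L,L]}$ and $g$ and decrease to them. Each of them dominates $f_\lambda|_{[-L,L]}$, respectively $g_\lambda$, for large $\lambda$. So Step 1 gives $\liminf Z_\lambda\ge\Pp(\Ss(f,g)<r)$.
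\end{proof}

\subsection{The field $X$}
We repeatedly use the following fact, familiar from proofs of slow decorrelation \cite{CFP}:
\begin{equation}\label{same}
\parbox{0.85\textwidth}{if $U_\lambda\le V_\lambda+o(1)$ in probability, and $U_\lambda$, $V_\lambda$ have the same limit law, then $U_\lambda-V_\lambda\to0$ in probability.}
\end{equation}
For a critical site $b$ with clock $S_b$, put
\[
S_b^\sharp(u)=\sigma^{-1}\big(2\sigma^2u-S_b(s_b+2\sigma^2u/\omega)+S_b(s_b)\big),\qquad \bar S_b(\theta)=\lambda^{-1/2}\sigma S_b^\sharp(\sigma\theta/2).
\]
The pair $(S_b^\sharp,\bar S_b)$ converges to a pair of independent Brownian motions, of variances $2$ and $1$.

\begin{proposition}\label{prop:X}
The field $X$ converges to $\hh$ in the sense of Theorem \ref{thm:main}, jointly with the processes $\bar S_b$, whose limits are independent of $\hh$.
\end{proposition}
\begin{proof}
First take fixed locations. List them and the critical sites before them in increasing order. We show by induction that the functions $X(y,\cdot)$, made upper semicontinuous, converge jointly in $\UC$ together with the $\bar S_b$ met so far. We start from $\delta_0$.

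\emph{A noncritical medium $[x',x'')$.} Condition on everything to its left. By Lemma \ref{lem:props}(c), the probability that $X(x'',\cdot)+g\le r$ lies, up to $o(1)$, between the numbers $Z_\lambda(X(x',\cdot)-r\pm o(1),g)$. By the Skorokhod representation and \eqref{envelope}, Theorem \ref{thm:inflow} applies. Taking for $g$ a finite maximum of constants on compact intervals, we get joint convergence of the suprema of $X(x'',\cdot)$ over such intervals. This is convergence in law in $\UC$ \cite{OTV}, with the transition rule of $\hh$. Taking $g=\delta_{v_\lambda}$, we see that $X(x'',v_\lambda)$ converges in law to $\hh(x'',v)$. Convergence in $\UC$ forces any joint subsequential limit of $X(x'',v_\lambda)$ to be at most $\hh(x'',v)$. So it equals $\hh(x'',v)$.

\emph{A critical site $b$.} If $b=0$, then $X(0+,\cdot)=S_0^\sharp$ on $[0,\infty)$, and there is nothing to prove. Let $b>0$ and
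\[
\hat X(v)=\sup_{u\le v}\{X(b,u)+S_b^\sharp(v)-S_b^\sharp(u)\}.
\]
The clock is independent of $\F_b$. By \eqref{envelope}, the supremum is nearly attained in a tight range of $u$. So $\hat X\to\hh(b+,\cdot)$ locally uniformly, jointly with the earlier data. By \eqref{reflect}, $X(b+,\cdot)\le\hat X+o(1)$. If $p(b)$ were $0$, this would be an equality up to $o(1)$. The limit in Lemma \ref{lem:BBP} does not depend on $p(b)$, so $X(b+,v)$ and $\hat X(v)$ have the same limit law. By \eqref{same} their difference tends to $0$ for every $v$. Hence $X(b+,\cdot)\to\hh(b+,\cdot)$ in $\UC$.

\emph{Moving locations.} Let $x'<x''$ be $x$ and $x_\lambda$ in increasing order, and $N=\lambda(x''-x')=o(\lambda)$. By Lemma \ref{lem:BBP}, $X(x',v_\lambda)$ and $X(x'',v_\lambda)$ have the same limit law. Let $t$ be the time corresponding to $v_\lambda$ at $x'$. By \eqref{same} it suffices to show that
\[
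A_{x''}(t+s_{x''}-s_{x'})-A_{x'}(t)\le m_{x''}-m_{x'}+o(\sigma)
\]
in probability. If $N\le\sqrt\sigma$, this follows from $A_{x''}\le A_{x'}$ and \eqref{rate}. If $N>\sqrt\sigma$, bound $A_{x'}$ above by the wedge at $(t,A_{x'}(t))$. Then use Lemma \ref{lem:props}(a),(c) and Proposition \ref{prop:onepoint}, in which $\varrho\asymp N^{1/3}=o(\sigma)$.
\end{proof}

\subsection{The field $Y$}
We use part 3 of \cite[Theorem 2.12]{BP}: if $[0,x)$ contains $n$ critical sites, then $Y(x,\theta)$ converges in law to $\sqrt\theta$ times the top eigenvalue of an $n\times n$ GUE matrix with unit variances. By \eqref{eig} this is the law of $\mathfrak y(x,\theta)$.

\begin{proposition}\label{prop:Y}
$Y(x,\theta)$ differs by $o(1)$, in probability, from the last passage value at $\theta$ across the processes $\bar S_b$, $b<x$. Thus Theorem \ref{thm:main} holds for $k=1$.
\end{proposition}
\begin{proof}
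Let $L_j(v)$ be the last passage value from $0$ to $v\ge0$ across the first $j$ processes $S^\sharp_b$. Put $f^0(v)=-|v|$, and $f^j(v)=L_j(v^+)-v^-$ for $j\ge1$. With probability $1-o(1)$, throughout the windows,
\begin{equation}\label{holder}
|S_b^\sharp(u)-S_b^\sharp(v)|\le K(1+|u-v|)^{1/2},\quad\text{and hence}\quad|f^j(u)-f^j(v)|\le2|u-v|+CK^2 .
\end{equation}
We claim that, with probability $1-o(1)$, $X(y,\cdot)\le f^j+CK^3$ in the window, where $j$ is the number of critical sites passed. This holds at the start.

To cross a noncritical medium, condition on the left and apply Lemma \ref{lem:tail} with $M=3$, $f=f^j+CK^3$ and $g=-f-K^3$. There are at most $\lambda^2$ terms, each at most $e^{CK^2-K^3}$. To cross a critical site use \eqref{reflect}. By \eqref{holder},
\[
\sup_{u\le v}\{f^j(u)+S_b^\sharp(v)-S_b^\sharp(u)\}\le f^{j+1}(v)+CK^2 .
\]
This proves the claim. Since $Y(x,\theta)=\lambda^{-1/2}\sigma X(x,\sigma\theta/2)$, it bounds $Y(x,\theta)$ above by the stated last passage value plus $o(1)$. Both have the same limit law, so \eqref{same} applies.
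\end{proof}

\section{Independence}\label{sec:indep}

\subsection{Setup}
Let $\omega_1<\dots<\omega_k$. For each $i$ let $E_i$ be a finite intersection of events $\{X^{\omega_i}(x,v_\lambda)\le r\}$ and $\{Y^{\omega_i}(x,\theta)\le r\}$, where no $r$ is an atom of the corresponding limit law. By the end of the proof of Proposition \ref{prop:X}, we may take the locations fixed. It remains to prove that
\begin{equation}\label{goal}
\Pp(E_1\cap\dots\cap E_k)-\prod_i\Pp(E_i)\to0 .
\end{equation}
Each condition in $E_i$ has the form $A_x(t)\ge m$, with $m=\lambda\ell_{\omega_i}(t/\lambda,x)+o(\lambda)$. Let $\tau^*$ be a large constant, so that all times below are less than $\lambda\tau^*$. Fix $\eps>0$ smaller than all the locations and roadblocks. In this section $y\ge\eps$, and $y$ may also stand for $y+$.

Define independent dual processes $B^i_y$, $i=1,\dots,k$, running in the direction of decreasing $y$. Start from the constant path $-C\lambda$, with $C$ large, and apply the dual medium. On reaching the location $x$ of a condition $A_x(t)\ge m$ of $E_i$, replace the path by its maximum with $B^{t,m}$. Set
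\[
\psi_i(y,A)=\E\,\Theta(A,B_y^i).
\]
Let $E_i^y$ be the intersection of the conditions of $E_i$ at locations $\ge y$. Call $i$ \emph{alive} at $y$ if there is such a condition. Indices which are not alive are omitted from products. We have
\[
\big(\mathbf 1_{A(t)\ge m+K}-\lambda^{-10}\big)\Theta(A,B)\le\Theta(A,B\vee B^{t,m})\le\mathbf 1_{A(t)\ge m}\Theta(A,B).
\]
By duality and induction over the conditions, $\psi_i(y,A_y)$ is at most $\Pp(E_i^y\mid\F_y)$. Up to $o(1)$, it is at least the same probability with all thresholds raised by $K$. Since the $r$'s are not atoms,
\begin{equation}\label{psi}
\psi_i(y,A_y)=\Pp(E_i^y\mid\F_y)+o(1)\quad\text{in }L^1 .
\end{equation}

\subsection{Localization}
Choose $\omega_i<w_i^-<w_i^+<\omega_{i+1}$. If some $j>i$ is alive at $y$, define the \emph{gap}
\[
J_i(y)=\big[\lambda\tau_{w_i^-}(y),\ \lambda\tau_{w_i^+}(y)\big].
\]
In that case $w_i^+<\omega_j\le\W_y$, and $|J_i(y)|\ge c\lambda$. The gaps are disjoint and ordered. Let $I_i(y)$ be the time interval between $J_{i-1}(y)$ and $J_i(y)$; it is unbounded on a side where the gap is absent.

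Fix a small $\delta>0$. Call a path $A\ge0$ \emph{good at $y$} if, for each gap $J_i(y)$,
\begin{gather*}
A(\lambda\tau)\ge\lambda\big(\ell_{w_i^\pm}(\tau,y)-\delta\big)\quad\text{for all }\tau\in[0,\tau^*],\\
A(\lambda\tau)\le\lambda\big(\ell_{w_i^+}(\tau,y)+\delta\big)\quad\text{at }\tau=\tau_{w_i^+}(y).
\end{gather*}
A good path has at most $w_i^+|J_i(y)|+2\delta\lambda+1$ jumps in $J_i(y)$.

\begin{lemma}\label{lem:local}
With probability $1-o(1)$, $A_y$ is good at $y$ for all $y\ge\eps$. If $\delta$ is small, $i$ is alive at $y$, and two paths good at $y$ agree on $I_i(y)$, then their values of $\psi_i(y,\cdot)$ differ by at most $C\lambda^{-10}$.
\end{lemma}
\begin{proof}
Let $w$ be admissible at $x''$. Apply Lemma \ref{lem:wedge} with $w_1<w_2<w$ close to $w$, and use the mean value theorem in $\log w$. For any $\delta'>0$ and $|s_1|,|s_2|\le\lambda\tau^*$, uniformly in $x'<x''$, we get
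\begin{equation}\label{macro}
\begin{gathered}
1-Z_{[x',x'')}(A^{s_1,m_1},B^{s_2,m_2})\le e^{-c\lambda}\\
\text{whenever}\quad m_2-\lambda\ell_w(s_2/\lambda,x'')\le m_1-\lambda\ell_w(s_1/\lambda,x')-\delta'\lambda .
\end{gathered}
\end{equation}
With $x'=0$, this gives the lower bounds on $A_y$ on a fixed fine grid of points $(\tau,y)$. The upper bound holds on a grid of $y$'s by Proposition \ref{prop:onepoint}. Both extend off the grid, because $A_y(s)$ is monotone in each variable and \eqref{rate} holds.

Next, uniformly in $y$, with probability at least $1-e^{-c\lambda}$,
\begin{equation}\label{dualbound}
B_y^i(\lambda\tau)\le\lambda\big(\ell_{\omega_i}(\tau,y)+\delta\big),\qquad\tau\in[0,\tau^*].
\end{equation}
Indeed, the inserted wedges satisfy this with $o(1)$ in place of $\delta$. Suppose that $B$ satisfies it at $x''$ with some $\delta''$. On the relevant times, $B$ is dominated by boundedly many wedges lying at most $(\delta''+\delta')\lambda$ above the line. Its dual output at $y$ obeys $\Pp(B'(s-)>m)\le1-Z_{[y,x'')}(A^{s,m},B)$. So Lemma \ref{lem:props}(b) and \eqref{macro}, applied on a grid of times, give the bound at $y$ with $\delta''+C\delta'$. Iterating over the finitely many insertions proves \eqref{dualbound}.

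By strict convexity of $\Phi_1(\cdot\mid y)$, for small $\delta$ we have $\ell_{w_i^-}-\ell_{\omega_i}\ge3\delta$ when $\tau\ge\tau_{w_i^-}(y)$, and $\ell_{w_{i-1}^+}-\ell_{\omega_i}\ge3\delta$ when $\tau\le\tau_{w_{i-1}^+}(y)$. So on the event \eqref{dualbound}, a good path exceeds $B_y^i+K$ outside $I_i(y)$. The factors of \eqref{Theta} with $b_k\notin I_i(y)$ then have product at least $1-\lambda^{-10}$. The other factors are the same for the two paths.
\end{proof}

\begin{lemma}\label{lem:busy}
Let $a\in[c,1/c]$ and $\nu\in[0,1]$. Let $J$ be an interval with $|J|\ge c\lambda$ which contains at most $\lambda/c$ input jumps. For any initial queue, the probability that the queue stays nonempty on $J$ and the output has at most $(a-c)|J|$ jumps in $J$ is at most $e^{-c'\lambda}$, where $c'>0$ depends only on $c$ and $q$.
\end{lemma}
\begin{proof}
Cut $J$ into unit intervals. Call one \emph{calm} if it contains at most $M$ input jumps. Take $M$ so large that the fraction of the others is less than $c^2/4$. Let $n$ be the number of output jumps in a calm interval. If it begins with $\eta\ge2\eta_0$, then $n$ dominates the minimum of $\eta_0$ and a Poisson variable of mean $a(1-q^{\eta_0})$. For large $\eta_0$ this minimum has mean greater than $a-c/4$. If the interval begins with $\eta<2\eta_0$, the queue empties in it with probability bounded below in terms of $\eta_0$ and $M$. In both cases, for small $\theta>0$,
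\[
\E\big[e^{-\theta n};\ \text{the queue stays nonempty}\big]\le e^{-\theta(a-c/2)} .
\]
Multiply over the calm intervals and apply Markov's inequality.
\end{proof}

Whenever a gap $J_i(y)$ is defined behind a server or a capture, the speed of that server or capture is at least $\omega_{i+1}>w_i^+$. So for small $\delta$, a good output has few enough jumps in $J_i(y)$ for Lemma \ref{lem:busy} to apply. By \eqref{rate} we may assume that $A_{0+}(\lambda\tau^*)\le C\lambda$, and this bounds the number of jumps of all later paths.

\subsection{Factorization}
\begin{proposition}\label{prop:factor}
$\Pp(E_1\cap\dots\cap E_k\mid\F_\eps)=\prod_i\Pp(E_i\mid\F_\eps)+o(1)$ in $L^1$.
\end{proposition}
\begin{proof}
We prove the same statement for the events $E_i^y$ and $\F_y$, moving $y$ to the left through the roadblocks and the locations of the conditions. A condition at $y$ is $\F_y$-measurable, so its indicator factors out exactly. By \eqref{psi}, it is enough to show that the conditional expectation of $\prod_i\psi_i$ factorizes, up to $o(1)$ in $L^1$, across a continuum piece and across a roadblock.

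\emph{A continuum piece.} On an interval free of roadblocks and conditions, $\psi_i(y)=\psi_i(y,A_y)$ is a $[0,1]$-valued martingale, by duality. It has finite variation, and it jumps only at captures. By the product rule, the increment of $\prod_i\psi_i$ is a martingale increment plus a remainder which is at most
\begin{equation}\label{cov}
C\sum_{\text{captures}}\ \sum_{i<j}|\Delta\psi_i\,\Delta\psi_j| .
\end{equation}
The quadratic variation of a $[0,1]$-valued martingale has bounded second moment. So \eqref{cov} is uniformly integrable, and we only need it to vanish in probability.

Captures before time $\lambda\tau^*$ occur at total rate at most $C\lambda^2$. By Lemma \ref{lem:busy}, the expected number of them whose busy period covers a whole gap and whose output is good is at most $C\lambda^2e^{-c'\lambda}$. So with probability $1-o(1)$ there are at most $C\lambda^2$ captures, all paths are good, and no busy period covers a gap. Each busy period then meets at most one of the intervals $I_i(y)$. By Lemma \ref{lem:local}, all but at most one of the jumps $\Delta\psi_i$ are $O(\lambda^{-10})$. Thus \eqref{cov} is $O(\lambda^{-8})$.

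\emph{A roadblock $b$.} Given $A_b$, let $A^1,A^2,\dots$ be independent outputs of the server at $b$, with queues $\eta^1,\eta^2,\dots$. The difference $\eta^i-\eta^{i+1}$ moves by unit steps. If it does not vanish in $J_i(b+)$, then one of the two queues is nonempty throughout that gap. This has probability $o(1)$, by Lemmas \ref{lem:local} and \ref{lem:busy}.

Let $A^*$ follow $A^1$ until $\eta^1$ and $\eta^2$ first meet in $J_1(b+)$, then follow $A^2$ until $\eta^2$ and $\eta^3$ first meet in $J_2(b+)$, and so on. If a meeting does not occur, $A^*$ makes no further switches. By the strong Markov property, $A^*$ has the conditional law of $A_{b+}$. With probability $1-o(1)$, all these paths are good and $A^*=A^i$ on $I_i(b+)$. By Lemma \ref{lem:local},
\[
\E\Big[\prod_i\psi_i(b+,A^*)\,\Big|\,\F_b\Big]=\prod_i\E\big[\psi_i(b+,A^i)\mid\F_b\big]+o(1)\quad\text{in }L^1 .\qedhere
\]
\end{proof}

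\subsection{Completing the proof of Theorem \ref{thm:main}}
At most one label equals $\xi(0)$. By Proposition \ref{prop:factor} and \eqref{psi}, \eqref{goal} follows once we show, for each $\omega=\omega_i<\xi(0)$, that
\begin{equation}\label{trivial}
\lim_{\eps\to0}\limsup_{\lambda\to\infty}\E\big|\psi_i(\eps,A_\eps)-\Pp(E_i)\big|=0 .
\end{equation}
The fluctuations of $A_\eps(s_\eps)$ are of order $\eps^{1/3}\sigma$. So $A_\eps(s_\eps)\le m_\eps+\eps^{1/4}\sigma$ with probability tending to $1$ as $\lambda\to\infty$ and then $\eps\to0$. Let $P$ be an independent Poisson process of rate $3\xi^*$ started at time $s_\eps$. By \eqref{rate}, with probability $1-o(1)$, for all $s$,
\[
A_\eps(s)-A_\eps(s_\eps)\le K+2\xi^*(s-s_\eps)^+\le P(s)+2K .
\]
The middle expression is deterministic, and $\psi_i(\eps,\cdot)$ is nondecreasing. Hence, outside an event of small probability,
\[
\psi_i(\eps,A_\eps)\le c_\lambda(\eps)+o(1),\qquad c_\lambda(\eps):=\E\,\psi_i\big(\eps,P+\lceil m_\eps+\eps^{1/4}\sigma\rceil+2K\big).
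\]

Consider the model restarted at location $\eps$ and time $s_\eps$, with source rate $3\xi^*$. The number $c_\lambda(\eps)$ is at most the probability of $E_i$ in that model, with heights counted from $m_\eps$ and thresholds lowered by $\eps^{1/4}\sigma+2K+1$. The restarted model has the same critical sites, and for small $\eps$ our points keep their phases. Propositions \ref{prop:X} and \ref{prop:Y} give it the same limit fields, with $\gamma_\omega(x)-\gamma_\omega(\eps)$ in place of $\gamma_\omega(x)$. By continuity of $\LL$ and \eqref{shape},
\[
\limsup_{\eps\to0}\limsup_{\lambda\to\infty}c_\lambda(\eps)\le\lim_{\lambda\to\infty}\Pp(E_i).
\]
So the positive part of $\psi_i(\eps,A_\eps)-\Pp(E_i)$ is small in $L^1$. Its mean is $o(1)$ by \eqref{psi}. This proves \eqref{trivial}, and with it Theorem \ref{thm:main}. \qed

\appendix
\section{Brownian last passage percolation}\label{sec:app}

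\subsection{Preliminaries}
The directed landscape \cite[Section 10]{DOV} is continuous, has independent increments, and satisfies the metric composition law. The field $\LL(u,0;v,\gamma)+(u-v)^2/\gamma$ is stationary in $(u,v)$, and $\LL(\gamma^{2/3}u,0;\gamma^{2/3}v,\gamma)$ has the law of $\gamma^{1/3}\LL(u,0;v,1)$. For times in a compact interval there is a random $C$ such that
\begin{equation}\label{shape}
\LL(u,s;v,t)\le-\frac{(u-v)^2}{t-s}+C\log^2(2+|u|+|v|).
\end{equation}
For independent Brownian motions $\beta_k$ of variance $2$ and $u\ge0$, put
\begin{equation}\label{Lambda}
\Lambda_{\mathbf b}(u)=\max_{0=u_0\le\dots\le u_n=u}\sum_{k=1}^n\big(\beta_k(u_k)-\beta_k(u_{k-1})-2b_k(u_k-u_{k-1})\big).
\end{equation}
Let $\Lambda_{\mathbf b}=-\infty$ on $u<0$, and $\Lambda_\emptyset=\delta_0$. If $H_n$ is a standard $n\times n$ Hermitian Brownian motion, then as processes \cite{OY,BBO},
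\begin{equation}\label{eig}
\Lambda_{\mathbf b}(u)\overset{d}{=}\lambda_{\max}\big(\sqrt2H_n(u)-2u\operatorname{diag}\mathbf b\big).
\end{equation}
We also use two facts about the top eigenvalue. The first is that
\begin{equation}\label{LR}
\Pp\big(|\lambda_{\max}(H_k(1))-2\sqrt k|>t\big)\le Ce^{-ck^{1/4}t^{3/2}},
\end{equation}
by \cite{LR} together with Gaussian concentration for $t\ge\sqrt k$. The second is the BBP limit for the GUE (\cite{Pec}, and \cite{BW} for unequal spikes): if $D$ is diagonal with nonzero entries $\sqrt N(1-b_iN^{-1/3})$, $i\le n$, then the law of $N^{1/6}(\lambda_{\max}(H_N(1)+D)-2\sqrt N)$ converges to $F_{\mathbf b}$.

Both lemmas below are due to Vir\'ag \cite{Vir}, up to the form of the statements. We include proofs for completeness.

\subsection{BBP statistics of the landscape}
\begin{lemma}\label{lem:DLBBP}
The distribution function of $\Ss(\Lambda_{\mathbf b}(\cdot-u),\Lambda'_{\mathbf b'}(v-\cdot))$ is the right side of \eqref{BBPlaw} for $\mathbf b\cup\mathbf b'$.
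\end{lemma}
\begin{proof}
Since $\Lambda_{\mathbf b-c}(u)=\Lambda_{\mathbf b}(u)+2cu$, stationarity and scaling reduce the claim to $u=v=0$ and $\gamma=1$. Take $N$ standard driftless lines on $[0,1]$. Precede them by lines with drifts $\sqrt N(1-b_iN^{-1/3})$, and follow them by lines with the drifts given by $\mathbf b'$ in the same way. The total last passage value is $2\sqrt N+N^{-1/6}M_N$, where
\[
M_N=\sup\big\{\Lambda_{\mathbf b}(u)+\Ss_N(u,-u')+\Lambda'_{\mathbf b'}(u'):\ u,u'\ge0,\ u+u'\le N^{1/3}/2\big\}.
\]
Here $\Ss_N$ is the rescaled passage value across the driftless lines, which converges locally uniformly in law to $\LL(\cdot,0;\cdot,1)$ \cite[Theorem 1.3]{DOV}. By \eqref{eig} and the BBP limit, the law of $M_N$ converges to $F_{\mathbf b\cup\mathbf b'}$. The part of the supremum with $u+u'\ge L$ is at most $\tilde M_N-2L$, where $\tilde M_N$ is the same supremum with all parameters lowered by $1$. As $\tilde M_N$ is tight, we may pass to the limit under the supremum.
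\end{proof}

\subsection{Signed mixtures}
\begin{lemma}\label{lem:mixture}
Let $f$ be continuous on $[0,\infty)$ with $f(u)\ge-C(1+u)$, and let $\eps>0$. There are $R$, $n$ and a random continuous function $\hat f$ such that:
\begin{enumerate}
\item[(i)] the law of $\hat f+R$ is $\int\operatorname{Law}(\Lambda_{\mathbf b})\,\mu(d\mathbf b)$ for a finite signed measure $\mu$ on $\R^n$;
\item[(ii)] with probability at least $1-\eps$, $\hat f\le f+\eps$ on $[0,\infty)$ and $\hat f\ge f-\eps$ on $[\eps,1/\eps]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L_k(u)$ be the last passage value from line $k$ at time $0$ to line $1$ at time $u$, across driftless lines of variance $2$. Then $L_1\le L_2\le\cdots$. For $\mathbf h=(h_1\ge\dots\ge h_n)$ put $\Gamma_{\mathbf h}=\max_k(h_k+L_k)$. Write $\mathcal JF(u)=uF(1/u)$. Time inversion preserves the law of $H_n$, so by \eqref{eig} $\mathcal JL_k$ has the law of $L_k$.

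\emph{Step 1: inversion, after Dieker and Warren \cite{DW}.} Let $\mathbf h$ list the largest entries of the rows of a uniformly random Gelfand--Tsetlin pattern with top row $\mathbf z=(z_1>\dots>z_n)$, starting from that row. By \cite[Section 4]{War} and the Markov property at time $1$, for almost every $\mathbf z$ the process $\Gamma_{\mathbf h}$ has the law of $\lambda_{\max}(\sqrt2H_n(\cdot)+\operatorname{diag}\mathbf z)$. Hence $\mathcal J\Gamma_{\mathbf h}$ has the law of $\Lambda_{-\mathbf z/2}$.

For a function $\Psi$, let $I\Psi(\mathbf z)$ be the Lebesgue integral of $\Psi(\mathbf h)$ over the patterns with top row $\mathbf z$. Applying $-\partial_{z_n},\dots,-\partial_{z_2}$ in turn pins the next row at $(z_2,\dots,z_n)$. By induction, $\prod_k(-\partial_{z_k})^{k-1}I\Psi=\Psi$ for smooth $\Psi$. Let $\chi$ be a smooth probability density with compact support in the open chamber. Integration by parts gives
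\[
\int\chi\,\Psi=\int\Big(\prod_k\partial_{z_k}^{k-1}\chi\Big)\,I\Psi .
\]
Both sides integrate $\Psi$ against finite measures, so the identity extends to bounded measurable $\Psi$. Thus if $\mathbf h$ has density $\chi$, then $\hat f=\mathcal J\Gamma_{\mathbf h}-R$ satisfies (i).

\emph{Step 2: choice of $\mathbf h$.} For $\delta>0$ and large $k$, with probability at least $1-e^{-k^{1/5}}$,
\begin{equation}\label{conc}
|L_k(u)-\sqrt{8ku}|\le\delta(1+u)\qquad\text{for all }u\ge0 .
\end{equation}
On the mesh $k^{-2}\Z_{\ge0}$ this follows from \eqref{LR} and a union bound. It extends between mesh points because increments of $L_k$ are at least those of line $1$.

Take points $u_i$ with spacing $1/R$ covering $[\eps,1/\eps]$, and put
\[
k_i=\Big\lceil\frac{(R+f(u_i))^2}{2u_i}\Big\rceil,\qquad a_i=-\frac{R+f(u_i)}{u_i},\qquad n=\max_ik_i .
\]
For $h_k=\max\{a_i:k_i\ge k\}$ we have $\Gamma_{\mathbf h}=\max_i(a_i+L_{k_i})$. Choose $\chi$ supported within distance $\delta$ of this vector. Apply \eqref{conc} to each $\mathcal JL_{k_i}$. With probability tending to $1$ as $R\to\infty$, the function $\hat f$ is within $3\delta(1+u)$ of
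\[
\max_i\Big\{f(u_i)-(R+f(u_i))\big(\sqrt{u/u_i}-1\big)^2\Big\}.
\]
For small $\delta$ and then large $R$ this gives (ii). Near $u_i$ we use the uniform continuity of $f$, and away from $u_i$ the subtracted term is at least $cR(1+u)$.
\end{proof}

\begin{thebibliography}{ACH24b}
\bibitem[ACH24a]{ACH1} A. Aggarwal, I. Corwin, M. Hegde, Scaling limit of the colored ASEP and stochastic six-vertex models, arXiv:2403.01341.
\bibitem[ACH24b]{ACH2} A. Aggarwal, I. Corwin, M. Hegde, KPZ fixed point convergence of the ASEP and stochastic six-vertex models, arXiv:2412.18117.
\bibitem[Bar15]{Bar} G. Barraquand, A phase transition for $q$-TASEP with a few slower particles, Stochastic Process. Appl. 125 (2015).
\bibitem[BBO05]{BBO} P. Biane, P. Bougerol, N. O'Connell, Littelmann paths and Brownian paths, Duke Math. J. 130 (2005).
\bibitem[BBP05]{BBP} J. Baik, G. Ben Arous, S. P\'ech\'e, Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices, Ann. Probab. 33 (2005).
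\bibitem[BBW16]{BBW} A. Borodin, A. Bufetov, M. Wheeler, Between the stochastic six vertex model and Hall--Littlewood processes, arXiv:1611.09486.
\bibitem[BCF14]{BCF} A. Borodin, I. Corwin, P. Ferrari, Free energy fluctuations for directed polymers in random media in $1+1$ dimension, Comm. Pure Appl. Math. 67 (2014).
\bibitem[BP18]{BP} A. Borodin, L. Petrov, Inhomogeneous exponential jump model, Probab. Theory Related Fields 172 (2018). Numbering follows arXiv:1703.03857.
\bibitem[BW13]{BW} J. Baik, D. Wang, On the largest eigenvalue of a Hermitian random matrix model with spiked external source II. Higher rank cases, Int. Math. Res. Not. (2013), arXiv:1104.2915.
\bibitem[CD18]{CD} I. Corwin, E. Dimitrov, Transversal fluctuations of the ASEP, stochastic six vertex model, and Hall--Littlewood Gibbsian line ensembles, Comm. Math. Phys. 363 (2018).
\bibitem[CFP12]{CFP} I. Corwin, P. Ferrari, S. P\'ech\'e, Universality of slow decorrelation in KPZ growth, Ann. Inst. Henri Poincar\'e Probab. Stat. 48 (2012).
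\bibitem[Dim20]{Dim} E. Dimitrov, Two-point convergence of the stochastic six-vertex model to the Airy process, arXiv:2006.15934.
\bibitem[DOV22]{DOV} D. Dauvergne, J. Ortmann, B. Vir\'ag, The directed landscape, Acta Math. 229 (2022).
\bibitem[DW08]{DW} A. B. Dieker, J. Warren, Determinantal transition kernels for some interacting particles on the line, Ann. Inst. Henri Poincar\'e Probab. Stat. 44 (2008).
\bibitem[DZ24]{DZ} D. Dauvergne, L. Zhang, Characterization of the directed landscape from the KPZ fixed point, arXiv:2412.13032.
\bibitem[EJS20]{EJS} E. Emrah, C. Janjigian, T. Sepp\"al\"ainen, Right-tail moderate deviations in the exponential last-passage percolation, arXiv:2004.04285.
\bibitem[FKZ22]{FKZ} C. Franceschini, J. Kuan, Z. Zhou, Orthogonal polynomial duality and unitary symmetries of multi-species ASEP$(q,\theta)$ and higher-spin vertex models via $*$-bialgebra structure of higher rank quantum groups, arXiv:2209.03531.
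\bibitem[FN15]{FN} P. Ferrari, P. Nejjar, Anomalous shock fluctuations in TASEP and last passage percolation models, Probab. Theory Related Fields 161 (2015).
\bibitem[KPS19]{KPS} A. Knizel, L. Petrov, A. Saenz, Generalizations of TASEP in discrete and continuous inhomogeneous space, Comm. Math. Phys. 372 (2019), arXiv:1808.09855.
\bibitem[LR10]{LR} M. Ledoux, B. Rider, Small deviations for beta ensembles, Electron. J. Probab. 15 (2010).
\bibitem[MQR21]{MQR} K. Matetski, J. Quastel, D. Remenik, The KPZ fixed point, Acta Math. 227 (2021).
\bibitem[OTV90]{OTV} G. O'Brien, P. Torfs, W. Vervaat, Stationary self-similar extremal processes, Probab. Theory Related Fields 87 (1990).
\bibitem[OY02]{OY} N. O'Connell, M. Yor, A representation for non-colliding random walks, Electron. Commun. Probab. 7 (2002).
\bibitem[P\'ec06]{Pec} S. P\'ech\'e, The largest eigenvalue of small rank perturbations of Hermitian random matrices, Probab. Theory Related Fields 134 (2006).
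\bibitem[Rai00]{Rai} E. Rains, A mean identity for longest increasing subsequence problems, arXiv:math/0004082.
\bibitem[Vir20]{Vir} B. Vir\'ag, The heat and the landscape I, arXiv:2008.07241.
\bibitem[War07]{War} J. Warren, Dyson's Brownian motions, intertwining and interlacing, Electron. J. Probab. 12 (2007).
\end{thebibliography}

\end{document}
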